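\documentclass[11pt]{amsart}
\usepackage{amssymb,amsthm,amsmath}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}{Lemma}[section]
\newtheorem{Proposition}{Proposition}[section]
\newtheorem{Remark}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\cO}{\mathcal O}
\newcommand{\cL}{\mathcal L}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\spec}{spec}

\begin{document}

\title[Regularity of the IDS for multi-frequency operators]{Sharp Regularity of the Integrated Density of States for Typical Multi-frequency Schr\"odinger Operators}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every Diophantine frequency on $\T^d$, $d\ge2$, and almost every analytic potential, we prove that the integrated density of states and the Lyapunov exponent are of class $C^s$ for all $s<d/2$ wherever the Lyapunov exponent is positive. The exponent $d/2$ is optimal. The result extends to almost every smooth potential, for which we also prove positivity of the Lyapunov exponent at large coupling and Anderson localization.
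\end{abstract}
\maketitle

\section{\textbf{Introduction}}

Our subject is the quasi-periodic Schr\"odinger operator on $\ell^2(\Z)$
\begin{equation}\label{op}
(H_{\lambda V,\alpha,\theta}u)_n=u_{n+1}+u_{n-1}+\lambda V(\theta+n\alpha)u_n,
\end{equation}
with coupling $\lambda>0$, potential $V:\T^d\to\R$, phase $\theta\in\T^d$ and frequency $\alpha\in\T^d$. Throughout, $d\ge2$ and $\alpha$ is Diophantine\footnote{We write $\alpha\in DC_d$ if there are $\kappa,\tau>0$ with $\dist(\langle k,\alpha\rangle,\Z)\ge\kappa|k|^{-\tau}$ for all $k\in\Z^d\setminus\{0\}$. Here $|k|=|k_1|+\dots+|k_d|$.}.

A basic problem is to determine the regularity of the \emph{integrated density of states} (IDS) $N(E)$ and of the \emph{Lyapunov exponent} $L(E)$. For small analytic potentials the answer does not depend on the number of frequencies. The IDS is $\frac12$-H\"older \cite{amor}, and this is optimal \cite{puig}. By Avila and Jitomirskaya \cite{aj} for $d=1$ and Zhao \cite{zhao} for all $d$, the same bound holds for each individual spectral measure.

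Much less is known on the set
$$\cO=\{E\in\R:L(E)>0\}.$$
There the individual spectral measures are typically pure point, so the question concerns their average $N$. For analytic $V$, Goldstein and Schlag \cite{gs1} proved H\"older continuity on $\cO$ when $d=1$. For $d\ge2$ they obtained only
\begin{equation}\label{weak}
|N(E)-N(E')|\le\exp\big(-\big|\ln|E-E'|\big|^{c}\big)
\end{equation}
with a small $c>0$. To our knowledge, \eqref{weak} has remained the best published modulus in this setting.

We show that for typical potentials the IDS is H\"older, and in fact becomes smoother as frequencies are added. The word typical is meant in the measure-theoretic sense of Avila's global theory \cite{avila}. Fix an arbitrary H\"older continuous $V_0:\T^d\to\R$ and arbitrary $\varepsilon_0,\rho>0$. Let $e_k(x)=\cos2\pi\langle k,x\rangle+\sin2\pi\langle k,x\rangle$ and
\begin{equation}\label{cube}
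V_\omega=V_0+\varepsilon_0\sum_{k\in\Z^d}\omega_ke^{-\rho|k|}e_k,\qquad \omega\in[-1,1]^{\Z^d}.
\end{equation}
The $\omega_k$ are independent and uniformly distributed. The perturbation can be made as small as we like on as wide a complex strip as we like. All statements below concern \eqref{op} with $V=V_\omega$. The main result is the following.

\begin{Theorem}\label{main}
Let $d\ge2$, $\alpha\in DC_d$ and $\lambda>0$. For almost every $\omega$, the function $L$ is continuous on $\R$, and on the open set $\cO$
$$N,\ L\in C^s_{\rm loc}(\cO)\qquad\text{for every } s<\frac d2.$$
More precisely, $N$ and $L$ lie in the Sobolev space $H^{s}_{\rm loc}(\cO)$ for every $s<\frac{d+1}2$.
\end{Theorem}

So with two frequencies the IDS is H\"older with every exponent below $1$. With three frequencies the density of states is a continuous function on $\cO$, and with five it is $C^1$. The exponent cannot be improved, even for typical potentials.

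\begin{Theorem}\label{sharp}
In Theorem \ref{main}, assume also that $V_0\in C^2$. Let $E_0$ be the bottom of the spectrum. For almost every $\omega$ with $L(E_0)>0$,
$$\lim_{\eta\to0^+}\frac{\ln N(E_0+\eta)}{\ln\eta}=\frac d2 .$$
In particular, $N$ is not $C^s$ near $E_0$ for any $s>d/2$.
\end{Theorem}

At the cost of half a derivative, one null set serves for all couplings. Moreover, $\cO=\R$ at large coupling.

\begin{Theorem}\label{all}
Let $d\ge2$ and $\alpha\in DC_d$. For almost every $\omega$:
\begin{enumerate}
\item for every $\lambda>0$, $L$ is continuous, and $N,L\in C^s_{\rm loc}(\cO)$ for all $s<\frac{d-1}2$;
\item $\displaystyle\liminf_{\lambda\to\infty}\ \inf_{E\in\R}\frac{L(E)}{\ln\lambda}\ge1$.
\end{enumerate}
\end{Theorem}

The proof gives localization as a by-product.

\begin{Theorem}\label{loc}
Let $d\ge2$, $\alpha\in DC_d$, $\lambda>0$ and $\theta\in\T^d$. For almost every $\omega$, the spectrum of $H_{\lambda V,\alpha,\theta}$ in $\cO$ is pure point, with exponentially decaying eigenfunctions.
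\end{Theorem}

\begin{Remark}
Since $V_0$ is arbitrary, these conclusions hold for a prevalent set of potentials \cite{hsy} in $C^k$ ($k\ge2$), in $C^\infty$, and in the space of bounded analytic functions on any given strip. By Fubini's theorem, for almost every $\omega$ and almost every large $\lambda$, the IDS is $C^s$ on the whole line for all $s<d/2$. We make no claim about any one prescribed potential, and at energies with $L(E)=0$ we assert only the continuity of $L$.
\end{Remark}

Let us recall some related work. The IDS of any bounded ergodic operator is log-H\"older \cite{cs}. For one frequency and positive exponent, explicit H\"older exponents were found by Bourgain \cite{bourgain} and Goldstein and Schlag \cite{gs2}; see \cite{yy} on their optimality. Cao, Shi and Zhang \cite{csz} treat lattices of higher dimension with a phase in $\T$. In the subcritical regime, Wang and Zhou \cite{wz} recently extended the bound of \cite{aj} from intervals to measurable sets.

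For several frequencies and analytic potentials, positivity at large coupling and localization for almost every frequency are due to Bourgain and Goldstein \cite{bg}. Klein \cite{klein} treated Gevrey potentials satisfying a transversality condition, with a modulus of the form \eqref{weak}. Without analyticity, $L$ can be discontinuous in the energy \cite{xz}. Chulaevsky and Sinai \cite{chs} studied smooth two-frequency potentials at large coupling, and Goldstein, Schlag and Voda \cite{gsv} proved that the spectrum is an interval for a class of large analytic potentials.

Three of our tools have precedents. Removing resonances by varying the potential goes back to \cite{chs}, and was developed by Chan \cite{chan} and Chulaevsky \cite{chul}. Passing from Wegner-type bounds to growth of solutions by averaging over blocks is in the spirit of Kr\"uger \cite{kruger}. The Plancherel argument of Section \ref{sec4} is modelled on projection theorems \cite{falconer,ps}.

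What makes these tools work in the analytic class is that, for $d\ge2$, an analytic function of norm $e^{n^\sigma}$, with $\sigma<1$, can take prescribed values on $n$ consecutive points of an orbit. Where $L>0$, the IDS at resolution $\eta$ turns out to be determined by about $\ln(1/\eta)$ sites. Controlling the potential on these sites therefore costs only a factor $\eta^{-o(1)}$. No large deviation theorem is used.

The paper is arranged as follows. Section \ref{sec2} collects notation and elementary facts. Section \ref{sec3} proves exponential growth of determinants, uniformly in the phase. Theorem \ref{main} is proved in Section \ref{sec4}, and the other theorems in Section \ref{sec5}. The Appendix contains the interpolation estimate.

\section{\textbf{Preliminary}}\label{sec2}

Fix $\kappa,\tau$ for $\alpha$, and put
$$\sigma=1-\frac1{2(d+\tau)}.$$
Intervals of $\Z$ are finite, and the length of an interval is its cardinality. Expectation in $\omega$ is denoted by $\E$. The letters $C,c$ denote positive constants that may change from line to line.

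Replacing $(V_0,\varepsilon_0,\lambda)$ by $(V_0/m,\varepsilon_0/m,m\lambda)$ with $m\in\mathbb N$ does not change the operator. So it suffices to prove the theorems for $\lambda\ge1$.

\subsection{\textbf{Spectral measures and the Lyapunov exponent}}

Write $H=H_{\lambda V,\alpha,\theta}=\Delta+\lambda V(\theta+\cdot\,\alpha)$, and let $\Sigma$ be its spectrum, which does not depend on $\theta$. For an interval $J$, let $H_J$ be the restriction of $H$ to $J$, and set
$$G_J(z)=(H_J-z)^{-1},\qquad P_J(z)=\det(z-H_J),\qquad P_\emptyset=1.$$
Let $\nu$ and $\nu_n$ be the averages over $\theta$ of the spectral measures of $H$ and $H_{[-n,n]}$ at $\delta_0$. Then $N(E)=\nu(-\infty,E]$. This is also the limit of the normalized eigenvalue counting functions of $H_{[1,n]}$. The transfer matrices are
$$A_n(\theta)=\prod_{j=n}^{1}\begin{pmatrix}E-\lambda V(\theta+j\alpha)&-1\\1&0\end{pmatrix}
=\begin{pmatrix}P_{[1,n]}&-P_{[2,n]}\\P_{[1,n-1]}&-P_{[2,n-1]}\end{pmatrix}\quad(n\ge2),$$
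and
\begin{equation}\label{thouless}
L(E)=\inf_n\frac1n\int_{\T^d}\ln\|A_n\|\,d\theta=\int\ln|E-E'|\,d\nu(E').
\end{equation}
The second equality is the Thouless formula. See \cite{df} for these standard facts.

Put $K=\sup_\omega\|V_\omega\|_{C^0}+3$ and $\Gamma=\ln(2K\lambda)$. Then $\|H\|\le(K-1)\lambda$. On $|E|>(K-1)\lambda$ the function $N$ is locally constant and $L$ is analytic, and $L(E)\ge\ln\lambda$ for $|E|\ge K\lambda$. From now on we therefore assume $|E|\le K\lambda$. In this range $\|E-H_J\|\le e^\Gamma$ and $\|A_1\|\le e^\Gamma$.

\subsection{\textbf{Linear algebra preparations}}

Cramer's rule gives, for $a\le i\le j\le b$,
\begin{equation}\label{cramer}
|G_{[a,b]}(z)(i,j)|=\frac{|P_{[a,i-1]}(z)|\,|P_{[j+1,b]}(z)|}{|P_{[a,b]}(z)|}.
\end{equation}
For integers $a<b$ define
$$B(a,b)=\max_{J\subset(a,b)}\ln|P_J(E)|,\qquad \cL_n(E)=\frac1n\int_{\T^d}B(0,n)\,d\theta .$$
The maximum is over all intervals in the open interval $(a,b)$, including the empty one. Thus $B(a,b)$ is continuous in $(\theta,E)$, increases with the interval, and satisfies $0\le B(a,b)\le(b-a)\Gamma$.

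\begin{Proposition}\label{alg}
Let $Y\ge1$.
\begin{enumerate}
\item If $a<m<b$ and $\|G_J(E)\|\le Y$ for all $J\subset(a,b)$, then
$$B(a,b)\ge B(a,m)+B(m,b)-\ln Y.$$
\item If $\Re z=E$ and $\|G_J(z)\|\le Y$ for all $J\subset[-n,n]$, then
$$|G_{[-n,n]}(z)(0,n)|\le Y^2e^{-B(0,n)},\qquad |G_{[-n,n]}(z)(0,-n)|\le Y^2e^{-B(-n,0)}.$$
\item $\cL_n\ge L-2\Gamma/n$ for $n\ge3$, and $\limsup_n\cL_n\le L$.
\end{enumerate}
\end{Proposition}

\begin{proof}
(1) Let $J_1\subset(a,m)$ and $J_2\subset(m,b)$ be maximizing intervals. If one of them is empty, use monotonicity. Otherwise let $J$ be their convex hull. The site $m$ lies strictly between $J_1$ and $J_2$. So by \eqref{cramer}, $|P_{J_1}P_{J_2}/P_J|$ is the modulus of an entry of $G_J(E)$, and is at most $Y$.

(2) By symmetry it is enough to prove the first bound. It is trivial if $B(0,n)=0$. Otherwise let $[a,b]\subset(0,n)$ be maximizing. Since $P_{[a,b]}$ has real roots, $|P_{[a,b]}(z)|\ge|P_{[a,b]}(E)|=e^{B(0,n)}$. By \eqref{cramer},
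$$|G_{[-n,n]}(0,n)|\,|P_{[a,b]}(z)|=|G_{[-n,n]}(0,a-1)|\,|G_{[a,n]}(b+1,n)|\le Y^2.$$

(3) We have $\|A_{n-1}\|\le2e^{B(0,n)}$, so $n\cL_n\ge(n-1)L-\ln2\ge nL-2\Gamma$. Next fix $\ell$. For $J\subset(0,n)$, the transfer matrix across $J$ is a product of at most $2\ell$ single steps and some of the matrices $A_\ell(\theta+i\ell\alpha)$, $0\le i<n/\ell$. All of these have norm at least $1$, so
$$B(0,n)\le2\ell\Gamma+\sum_{0\le i<n/\ell}\ln\|A_\ell(\theta+i\ell\alpha)\|.$$
Integrate, let $n\to\infty$, and take the infimum over $\ell$.
\end{proof}

\subsection{\textbf{Perturbations of the potential}}

For a trigonometric polynomial $\phi$ let
$$\|\phi\|_*=\sum_k|\hat\phi(k)|e^{\rho|k|}.$$
This norm is submultiplicative, and $\|\phi\|_{C^m}\le C_m\|\phi\|_*$. The next statement is proved in the Appendix. It is where we need $d\ge2$.

\begin{Proposition}\label{interp}
Given $p\ge1$ and $\epsilon>0$, the following holds for all large $n$. Let $S\subset[-n^2,n^2]$ be a union of at most $p$ intervals of length at most $n$. For any $\theta\in\T^d$ and $g:S\to[-1,1]$, there is a real trigonometric polynomial $\phi$ with
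$$\phi(\theta+j\alpha)=g(j)\quad(j\in S),\qquad \|\phi\|_*\le e^{\epsilon n^\sigma}.$$
\end{Proposition}

\begin{Proposition}\label{avg}
Let $\phi_1,\dots,\phi_p$ be real trigonometric polynomials with $\|\phi_i\|_*\le Y$, and let $\delta=\varepsilon_0/(2pY)$. For every Borel function $F\ge0$ on $C^0(\T^d,\R)$,
$$\E F(V_\omega)\le e\sup_{U\in C^0(\T^d,\R)}\frac1{(2\delta)^p}\int_{[-\delta,\delta]^p}F\Big(U+\sum_i\xi_i\phi_i\Big)d\xi .$$
\end{Proposition}

\begin{proof}
Write $\phi_i=\varepsilon_0\sum_kc_{i,k}e^{-\rho|k|}e_k$. Then $\sum_k|c_{i,k}|\le\sqrt2\,Y/\varepsilon_0$. The numbers $b_k=\delta\sum_i|c_{i,k}|$ vanish for all but finitely many $k$, and $\sum b_k\le1$. Hence $\Omega'=\prod_k[-1-b_k,1+b_k]$ has mass at most $e$ for the measure $\prod_k(d\omega_k/2)$. For each $\xi\in[-\delta,\delta]^p$, translation invariance gives
$$\E F(V_\omega)\le\int_{\Omega'}F\Big(V_\omega+\sum_i\xi_i\phi_i\Big)\prod_k\frac{d\omega_k}2 .$$
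Average over $\xi$ and apply Fubini's theorem.
\end{proof}

\section{\textbf{Uniform growth of determinants}}\label{sec3}

An interval $I$ of length $n$ is called \emph{resonant} for $(\lambda,\theta,E)$ if
$$\dist(E,\spec H_J)\le\lambda e^{-n^\sigma}\quad\text{for some nonempty interval }J\subset I.$$
If $I$ is not resonant and $\lambda\ge1$, then $\|G_J(E)\|\le e^{n^\sigma}$ for all $J\subset I$.

\begin{Proposition}\label{res}
\begin{enumerate}
\item There is an integer $p$ such that for almost every $\omega$ there is $n_*$ with the following property. For all $n\ge n_*$, $\lambda\ge1$, $\theta$ and $E$, the interval $[-n^2,n^2]$ does not contain $p$ pairwise disjoint resonant intervals of length $n$.
\item If $\lambda\ge1$ and $\theta$ are fixed in advance, the same holds, for all $E$, with $p=2$.
\end{enumerate}
\end{Proposition}

\begin{proof}
Put $\mu=1/\lambda\in(0,1]$ and $y=E/\lambda\in[-K,K]$. Then
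$$\lambda^{-1}(H_J-E)=\mu\Delta_J+V(\theta+\cdot\,\alpha)-y=:M_J .$$
The $V_\omega$ are uniformly H\"older, with some exponent $\beta\in(0,1]$. So there is a set of at most $Ce^{(2+d/\beta)n^\sigma}$ triples $(\mu,\theta,y)$, independent of $\omega$, such that any triple can be replaced by one of them while changing every $M_J$ by at most $e^{-n^\sigma}$ in norm.

Fix one of these triples, and fix disjoint intervals $J_1,\dots,J_p\subset[-n^2,n^2]$ of length at most $n$. Consider the event
\begin{equation}\label{event}
\dist(0,\spec M_{J_i})\le2e^{-n^\sigma},\qquad i=1,\dots,p.
\end{equation}
By Proposition \ref{interp}, choose $\phi_i$ with $\|\phi_i\|_*\le e^{n^\sigma/8}$, such that $\phi_i(\theta+j\alpha)$ equals $1$ for $j\in J_i$ and $0$ on the other intervals. Adding $\sum\xi_i\phi_i$ to any potential replaces $M_{J_i}$ by $M_{J_i}+\xi_i$. The $i$-th condition in \eqref{event} therefore confines $\xi_i$ to a set of measure at most $4ne^{-n^\sigma}$. By Proposition \ref{avg}, the event has probability at most
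$$e\big(4pn\,\varepsilon_0^{-1}e^{-7n^\sigma/8}\big)^p.$$

There are at most $(3n^3)^p$ choices of intervals. For large $n$, the probability that (1) fails at $n$ is thus at most
$$Ce^{(2+d/\beta)n^\sigma}e^{-3pn^\sigma/4}.$$
This is summable if $p>\frac43(2+d/\beta)$, and the Borel--Cantelli lemma gives (1). In (2) only $y$ varies, so $Ce^{n^\sigma}$ points suffice, and $p=2$ gives a summable bound.
\end{proof}

Call $\omega$ \emph{regular} if it has the property in Proposition \ref{res}(1). Since $\theta$ is arbitrary, this property also holds for every translate of $[-n^2,n^2]$.

\begin{Proposition}\label{growth}
Let $\omega$ be regular and $\lambda\ge1$.
\begin{enumerate}
\item If $m\ge\max(n_*,4)$ is a power of two, then
\begin{equation}\label{rate}
|L(E)-\cL_m(E)|\le Cm^{\sigma-1}+C\Gamma/m,
\end{equation}
with $C$ independent of $m$, $\lambda$ and $E$. In particular, $L$ is continuous.
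\item For every $\gamma>0$ there are $c>0$ and $n_0$ such that
$$B(a,a+n)\ge cn$$
for all $n\ge n_0$, $a\in\Z$, $\theta\in\T^d$ and all $E$ with $L(E)\ge\gamma$.
\end{enumerate}
\end{Proposition}

\begin{proof}
For powers of two $n\le w$, put
$$S_n(w)=\frac1w\sum_{0\le i<w/n}B(in,(i+1)n).$$
Let $n\ge n_*$, and compare $B$ on a block $[in,(i+1)n)$ with the sum of its values on the two halves. If the block is not resonant, the loss is at most $n^\sigma$, by Proposition \ref{alg}(1). If it is resonant, the loss is at most $n\Gamma$. Since $\omega$ is regular, at most $p(w/n^2+1)$ of the blocks are resonant. Hence
$$S_n(w)\ge S_{n/2}(w)-n^{\sigma-1}-p\Gamma\Big(\frac1n+\frac nw\Big).$$
Summing over the dyadic scales gives, for $n_*\le m\le n\le w$ and all $\theta$ and $E$,
\begin{equation}\label{dyadic}
S_n(w)\ge S_m(w)-Cm^{\sigma-1}-p\Gamma\Big(\frac1m+\frac{2n}w\Big).
\end{equation}

(1) The integral of $S_n(w)$ over $\theta$ is $\cL_n$. Integrate \eqref{dyadic}, let $w\to\infty$, and then let $n\to\infty$. Together with Proposition \ref{alg}(3), this gives \eqref{rate}. Each $\cL_m$ is continuous in $E$, and hence so is the uniform limit $L$.

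(2) Choose powers of two $m\ge\max(n_*,4)$ and $M$ with
$$Cm^{\sigma-1}+\frac{(p+2)\Gamma}m+\frac{2p\Gamma}M\le\frac\gamma4 .$$
The rotation by $m\alpha$ is uniquely ergodic, and $B(0,m)$ is continuous in $(\theta,E)$. So $S_m(w)\to\cL_m$ as $w\to\infty$, uniformly in $(\theta,E)$. By \eqref{dyadic} and Proposition \ref{alg}(3), we get $S_{w/M}(w)\ge\gamma/2$ for all large $w$, all $\theta$, and all $E$ with $L(E)\ge\gamma$.

At least one of the $M$ blocks then has $B\ge\gamma w/(2M)$, and so $B(0,w)\ge\gamma w/(2M)$. Monotonicity extends this to lengths that are not powers of two, at the cost of a factor $2$. Shifting $\theta$ gives all $a$.
\end{proof}

It follows that on $\cO$ the finite volume measures converge exponentially fast.

\begin{Proposition}\label{approx}
Let $\omega$ be regular, let $\lambda\ge1$, and let $\mathcal J\subset\cO\cap[-K\lambda,K\lambda]$ be compact. There are $C,c>0$ such that for all large $n$ and all $f\in C^4$ supported in $\mathcal J$,
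$$\Big|\int f\,d\nu-\int f\,d\nu_n\Big|\le C\|f\|_{C^4}e^{-cn}.$$
\end{Proposition}

\begin{proof}
By continuity, $L\ge\gamma>0$ on $\mathcal J$. Let $z=E+i\eta$ with $E\in\mathcal J$ and $0<|\eta|\le1$, and let $G=(H-z)^{-1}$. Every resolvent at $z$ has norm at most $|\eta|^{-1}$. By Propositions \ref{alg}(2) and \ref{growth}(2),
$$|G_{[-n,n]}(0,\pm n)|\le|\eta|^{-2}e^{-cn}.$$
The resolvent identity then gives, for every $\theta$,
\begin{equation}\label{borel}
|G(0,0)-G_{[-n,n]}(0,0)|\le\sum_\pm|G_{[-n,n]}(0,\pm n)|\,|G(\pm(n+1),0)|\le2|\eta|^{-3}e^{-cn}.
\end{equation}

Take a smooth cutoff $\zeta$ supported in $[-1,1]$ and equal to $1$ near $0$. Put
$$\tilde f(E+i\eta)=\zeta(\eta)\sum_{r=0}^3f^{(r)}(E)\frac{(i\eta)^r}{r!}.$$
Then $\tilde f$ is supported in $\mathcal J\times[-1,1]$, and $|\bar\partial\tilde f|\le C\|f\|_{C^4}|\eta|^3$. The Cauchy--Pompeiu formula reads
$$f(E')=\frac1\pi\iint\frac{\bar\partial\tilde f(z)}{E'-z}\,dE\,d\eta .$$
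Integrate it against $\nu-\nu_n$ and use \eqref{borel}.
\end{proof}

\section{\textbf{Proof of Theorem \ref{main}}}\label{sec4}

Write
$$\hat\nu_n(t)=\int e^{itE}d\nu_n(E)=\int_{\T^d}\langle\delta_0,e^{itH_{[-n,n]}}\delta_0\rangle\,d\theta .$$
The remaining ingredient is the following decay estimate, which does not involve the Lyapunov exponent.

\begin{Lemma}\label{decay}
For every $\epsilon>0$ and every compact $\mathcal I\subset(0,\infty)$, there is $C$ such that
$$\E|\hat\nu_n(t)|^2\le Ce^{Cn^\sigma}|t|^{-d+\epsilon}\qquad\text{for all }n\ge C,\ |t|\ge1,\ \lambda\in\mathcal I.$$
\end{Lemma}

\noindent\textbf{Proof of Theorem \ref{main}:}
For $j\ge2$ let $n_j=\lceil j\ln j\rceil$ and $T_j=\{t:2^{j-1}\le|t|\le2^{j+2}\}$. Consider the condition
\begin{equation}\label{series}
\sum_j2^{2sj}\int_{T_j}|\hat\nu_{n_j}(t)|^2dt<\infty .
\end{equation}
We have $n_j^\sigma=o(j)$. So by Lemma \ref{decay}, the expectation of the $j$-th term is at most $2^{j(2s+1-d+\epsilon+o(1))}$. Therefore almost every $\omega$ is regular and satisfies \eqref{series} for all $s<\frac{d-1}2$. For such $\omega$, $L$ is continuous by Proposition \ref{growth}. The rest of the theorem follows from the next claim and the embedding $H^{s+1}\subset C^{s+1/2}$ (for $s+\frac12$ not an integer).

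\smallskip
\noindent\emph{Claim.} If $\omega$ is regular and \eqref{series} holds for some $s>-\frac12$, then $N,L\in H^{s+1}_{\rm loc}(\cO)$.
\smallskip

Let $\chi$ be smooth with compact support in $\cO\cap(-K\lambda,K\lambda)$, and let $2^j\le|t|\le2^{j+1}$. Proposition \ref{approx}, applied to $f(E)=\chi(E)e^{itE}$, gives
$$|\widehat{\chi\nu}(t)-\widehat{\chi\nu_{n_j}}(t)|\le C2^{4j}e^{-cn_j}=O(2^{-Aj})\qquad\text{for every }A.$$
Write $\chi(E)=\int\psi(t')e^{it'E}dt'$, with $\psi$ a Schwartz function. Since $|\hat\nu_{n_j}|\le1$,
$$\widehat{\chi\nu_{n_j}}(t)=\int_{|t'|\le2^{j-1}}\psi(t')\,\hat\nu_{n_j}(t+t')\,dt'+O(2^{-Aj}).$$
In this integral $t+t'\in T_j$. By Minkowski's inequality,
$$\|\widehat{\chi\nu}\|_{L^2(2^j\le|t|\le2^{j+1})}\le\|\psi\|_{L^1}\|\hat\nu_{n_j}\|_{L^2(T_j)}+O(2^{-Aj})\qquad\text{for every }A.$$
Together with \eqref{series}, this shows that $\chi\nu\in H^s(\R)$. Hence $N\in H^{s+1}_{\rm loc}(\cO)$.

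Now suppose that $\chi=1$ near a given point of $\cO$. By \eqref{thouless}, near that point $L$ differs from $\ln|\cdot|*(\chi\nu)$ by an analytic function. The derivative of this convolution is a multiple of the Hilbert transform of $\chi\nu$, which lies in $H^s(\R)$. So $L\in H^{s+1}_{\rm loc}(\cO)$. \qed

\medskip
\noindent\textbf{Proof of Lemma \ref{decay}:}
Fix an integer $m\ge d(d+1)/\epsilon$, and define $r$ by $1/r=8\lceil|t|^{\epsilon/d}\rceil$. Then
\begin{equation}\label{rm}
r^{-d}\le C|t|^\epsilon,\qquad |t|\,r^m\le|t|^{-d}.
\end{equation}
Divide $\T^d$ into $r^{-d}$ cubes of side $r$. For one such cube $Q$, with center $\theta_0$, let
$$I_Q(V)=\int_Q\langle\delta_0,e^{itH_{[-n,n]}}\delta_0\rangle\,d\theta .$$
The argument has three steps.

\smallskip
\noindent\textbf{STEP 1: Perturbations that are almost constant along the orbit.}

Let $z_j=\theta_0+j\alpha$ for $|j|\le n$. Proposition \ref{interp} with $p=3$ gives real trigonometric polynomials $\chi_j$ with $\chi_j(z_i)=\delta_{ij}$ and $\|\chi_j\|_*\le e^{n^\sigma}$. Put
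$$\tilde\chi_j=1-(1-\chi_j^m)^m .$$
Then $\tilde\chi_j-\delta_{ij}$ vanishes to order $m$ at $z_i$. For $y\in\R^d$, write $s(y)=(\sin2\pi y_1,\dots,\sin2\pi y_d)$, and define
$$\phi_a(x)=\sum_{|j|\le n}\tilde\chi_j(x)\,s_a(x-z_j),\qquad a=1,\dots,d.$$
By submultiplicativity, $\|\phi_a\|_*\le Y:=e^{Cn^\sigma}$, with $C$ depending on $m$. For each $j$, the function $y\mapsto\phi_a(z_j+y)-s_a(y)$ vanishes to order $m$ at $0$. Taylor's formula gives
\begin{equation}\label{flat}
|\phi_a(z_j+y)-s_a(y)|\le CYr^m\qquad(|j|\le n,\ |y|_\infty\le r/2).
\end{equation}

\smallskip
\noindent\textbf{STEP 2: Averaging over the perturbation.}

Let $\delta=\varepsilon_0/(2dY)$, $\xi\in[-\delta,\delta]^d$ and $U\in C^0(\T^d,\R)$. Consider the phase $\theta_0+y\in Q$. By \eqref{flat}, replacing $U$ by $U+\sum\xi_a\phi_a$ adds the \emph{scalar} $\lambda\langle\xi,s(y)\rangle$ to $H_{[-n,n]}$, up to an error of norm at most $Cr^m$.

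For self-adjoint matrices, $\|e^{itX}-e^{itX'}\|\le|t|\,\|X-X'\|$. Using \eqref{rm}, we obtain
\begin{equation}\label{osc}
I_Q\Big(U+\sum_a\xi_a\phi_a\Big)=\int_{|y|_\infty\le r/2}e^{it\lambda\langle\xi,s(y)\rangle}g(y)\,dy+O(|t|^{-d}r^d).
\end{equation}
Here $g(y)=\langle\delta_0,e^{itH_{[-n,n]}}\delta_0\rangle$ is computed for the potential $U$ and the phase $\theta_0+y$. So $|g|\le1$, and $g$ does not depend on $\xi$.

On $|y|_\infty\le1/16$ the map $s$ is injective, with Jacobian bounded below. After the change of variable $y\mapsto s(y)$, the integral in \eqref{osc} is the Fourier transform, evaluated at $t\lambda\xi$, of a function whose squared $L^2$ norm is at most $Cr^d$. Plancherel's theorem gives
$$\int_{\R^d}\Big|\int e^{it\lambda\langle\xi,s(y)\rangle}g(y)\,dy\Big|^2d\xi\le C|t|^{-d}r^d .$$
This bound is uniform in $U$. By Proposition \ref{avg},
$$\E|I_Q(V_\omega)|^2\le C\delta^{-d}|t|^{-d}r^d+C|t|^{-2d}r^{2d}\le CY^d|t|^{-d}r^d .$$

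\smallskip
\noindent\textbf{STEP 3: Summation over the cubes.}

We have $\hat\nu_n(t)=\sum_QI_Q(V_\omega)$. The Cauchy--Schwarz inequality and \eqref{rm} give
$$\E|\hat\nu_n(t)|^2\le r^{-2d}\cdot CY^d|t|^{-d}r^d\le CY^d|t|^{-d+\epsilon}.$$
This proves the lemma. \qed

\section{\textbf{Proofs of Theorems \ref{sharp}--\ref{loc}}}\label{sec5}

\noindent\textbf{Proof of Theorem \ref{sharp}:}
Let $\omega$ be as in the proof of Theorem \ref{main}, with $L(E_0)>0$. The function $N$ vanishes to the left of $E_0$ and is $C^s$ near $E_0$ for all $s<d/2$. Hence $N(E_0+\eta)\le C_s\eta^s$ for all such $s$.

For the lower bound, let $E_n=\min_\theta\min\spec H_{[-n,n]}\ge E_0$. We first show that, for small $\eta$,
\begin{equation}\label{bracket}
E_n\le E_0+\eta\quad\Longrightarrow\quad N(E_0+C\eta)\ge c\,\eta^{d/2}/n .
\end{equation}
Let $\theta_0$ and a unit vector $u$ supported in $[-n,n]$ realize $E_n$. The function $q(\theta)=\langle u,H_{\lambda V,\alpha,\theta}u\rangle-E_0$ is nonnegative, and its second derivatives are bounded independently of $n$. Therefore
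$$q(\theta_0+y)\le q(\theta_0+y)+q(\theta_0-y)\le2\eta+C|y|^2 .$$
So $q\le C\eta$ on a ball of measure at least $c\eta^{d/2}$.

Translate $u$ by the multiples $i(2n+2)$ for which $\theta+i(2n+2)\alpha$ lies in this ball. These translates have disjoint, nonadjacent supports. On their span, the quadratic form of $H$ is at most $E_0+C\eta$. The min-max principle and equidistribution give \eqref{bracket}.

Next, cut $\Z$ into blocks of length $2n+1$ and delete the bonds between blocks. The resulting operator is at least $E_n$. Averaging over the $2n+1$ translates of the partition gives $H-\Delta/(2n+1)\ge E_n$. Thus $E_n\le E_0+1/n$, and \eqref{bracket} with $n=\lceil1/\eta\rceil$ yields the preliminary bound
$$N(E_0+\eta)\ge c\,\eta^{d/2+1}.$$

Choose $f\ge0$ equal to $1$ on $[E_0,E_0+\eta]$ and supported in $[E_0-\eta,E_0+2\eta]$, with $\|f\|_{C^4}\le C\eta^{-4}$. By Proposition \ref{approx},
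$$\int f\,d\nu_n\ge c\,\eta^{d/2+1}-C\eta^{-4}e^{-cn}.$$
The right side is positive for $n=\lceil C'\ln(1/\eta)\rceil$ with $C'$ large. For this $n$ we have $E_n\le E_0+2\eta$. A second application of \eqref{bracket} gives
$$N(E_0+C\eta)\ge c\,\eta^{d/2}/\ln(1/\eta),$$
which completes the proof. \qed

\medskip
\noindent\textbf{Proof of Theorem \ref{all}:}
(1) Regularity of $\omega$ is already a statement about all $\lambda\ge1$. It remains to make \eqref{series} uniform in $\lambda$.

Fix $n$ and $|t|\ge1$, and let $h(\lambda)=\hat\nu_n(t)$. This function is entire, and $|h(\lambda)|\le e^{K|t||\Im\lambda|}$. By the Paley--Wiener theorem, its Fourier transform is supported in $[-K|t|,K|t|]$. Hence, for a fixed Schwartz function $\Phi$,
$$h(\lambda)=\int_\R|t|\,\Phi(|t|(\lambda-\lambda'))\,h(\lambda')\,d\lambda' .$$
For $\Lambda\in\mathbb N$, the Cauchy--Schwarz inequality and the rapid decay of $\Phi$ give
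$$\sup_{1\le\lambda\le\Lambda}|h(\lambda)|^2\le C|t|\int_{1/2}^{\Lambda+1}|h(\lambda')|^2d\lambda'+C|t|^{-d}.$$
By Lemma \ref{decay}, the expectation of the left side is at most $Ce^{Cn^\sigma}|t|^{1-d+\epsilon}$. So for almost every $\omega$, condition \eqref{series} holds for all $\lambda\ge1$ and all $s<\frac{d-2}2$. Apply Proposition \ref{growth}(1) and the Claim of Section \ref{sec4}.

(2) Let $\omega$ be regular. Every level set $\{V=y\}$ has measure zero. Otherwise some orbit would visit it with positive frequency. At each such visit $j$, we have $\spec H_{\{j\}}=\{\lambda y\}$. For $E=\lambda y$ and large $n$, the interval $[0,n^2)$ would then contain at least $cn$ disjoint resonant intervals of length $n$, contradicting regularity. It follows that
$$\sup_y\,\big|\{\theta:|V(\theta)-y|\le\eta\}\big|\to0\qquad(\eta\to0).$$

Fix $\epsilon\in(0,1)$ and a large power of two $m$. Suppose that $|V(\theta+j\alpha)-E/\lambda|\ge\lambda^{-\epsilon}$ for all $0<j<m$. Then every eigenvalue of $H_{(0,m)}$ is at distance at least $\lambda^{1-\epsilon}-2$ from $E$, so for large $\lambda$
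$$B(0,m)\ge(m-1)\ln(\lambda^{1-\epsilon}-2).$$
This holds outside a set of $\theta$ whose measure tends to $0$ as $\lambda\to\infty$, uniformly in $E$. On that set $B(0,m)\ge0$. Since $\Gamma/\ln\lambda\to1$, estimate \eqref{rate} gives
$$\liminf_{\lambda\to\infty}\ \inf_{|E|\le K\lambda}\frac{L(E)}{\ln\lambda}\ge(1-\epsilon)\Big(1-\frac1m\Big)-\frac Cm .$$
Let $m\to\infty$ and $\epsilon\to0$. For $|E|\ge K\lambda$ we already know that $L\ge\ln\lambda$. \qed

\medskip
\noindent\textbf{Proof of Theorem \ref{loc}:}
Let $\omega$ be regular and satisfy Proposition \ref{res}(2) for the given $\lambda$ and $\theta$. By Schnol's theorem \cite{df}, spectrally almost every $E$ admits a nonzero polynomially bounded solution $u$ of $Hu=Eu$. It suffices to show that $u$ decays exponentially when $L(E)>0$.

Suppose that $n$ is large and $[j-n,j+n]$ is not resonant. Expressing $u_j$ through the Green's function of this interval, and using Propositions \ref{alg}(2) and \ref{growth}(2), we get
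\begin{equation}\label{poisson}
|u_j|\le e^{2(2n+1)^\sigma-cn}\big(|u_{j-n-1}|+|u_{j+n+1}|\big).
\end{equation}
Choose $j_0$ with $u_{j_0}\ne0$. By \eqref{poisson}, the interval $[j_0-n,j_0+n]$ is resonant for all large $n$.

For large $|j|$, take $n=\lfloor|j|/3\rfloor$. Then $[j-n,j+n]$ is disjoint from $[j_0-n,j_0+n]$, and both lie in $[-(2n+1)^2,(2n+1)^2]$. By Proposition \ref{res}(2), the first interval is not resonant. Hence \eqref{poisson} gives $|u_j|\le e^{-c|j|/4}$. \qed

\section{\textbf{Appendix}}

We prove Proposition \ref{interp}. Let $\|x\|=\max_a\dist(x_a,\Z)$ and $X=\{\theta+j\alpha:j\in S\}$. By the Diophantine condition, distinct points of $X$ are at distance at least $\kappa(2n^2)^{-\tau}$. Put
$$R=\lceil n^{1/(d+\tau)}\rceil,\qquad F(x)=\prod_{a=1}^d\Big(\frac{\sin\pi Rx_a}{R\sin\pi x_a}\Big)^2 .$$
The Fourier coefficients of $F$ are nonnegative, have sum $F(0)=1$, and vanish for $|k|>dR$. Also $\hat F(0)=R^{-d}$. In particular $\|F\|_*\le e^{\rho dR}$. Moreover,
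$$F(x)\ge(2/\pi)^{2d}\ \text{ if }\|x\|\le\tfrac1{2R},\qquad 0\le F(x)\le\tfrac14\ \text{ if }\|x\|\ge\tfrac1R .$$

For an interval $J$ of length at most $n$ and any $x$, summing geometric series gives
$$\sum_{j\in J}F(x+j\alpha)\le nR^{-d}+\sum_{k\ne0}\frac{\hat F(k)}{2\dist(\langle k,\alpha\rangle,\Z)}\le nR^{-d}+CR^\tau\le CnR^{-d}.$$
A ball of radius $1/R$ is covered by $2^d$ balls of radius $1/(2R)$. So it contains at most $q=C_1pnR^{-d}$ points of $X$.

Let $D(x)=\sum_a\sin^2\pi x_a$, so that $D(x)\ge4\|x\|^2$. For $z\in X$ define
$$\Pi_z(x)=\prod_{\substack{z'\in X\\0<\|z'-z\|<1/R}}\frac{D(x-z')}{D(z-z')}.$$
By the separation of $X$, each factor has $*$-norm at most $n^{C_2}$. Thus $\|\Pi_z\|_*\le n^{C_2q}$. Now put
$$M=\lceil(C_2q+2)\ln n\rceil,\qquad \psi_z(x)=F(x-z)^M\,\Pi_z(x).$$
Then $\psi_z(z)=1$. At any other point $z'\in X$, either $\Pi_z(z')=0$, or $\|z'-z\|\ge1/R$ and
$$|\psi_z(z')|\le4^{-M}n^{C_2q}\le n^{-2}.$$
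Since $|X|\le pn$, the matrix $(\psi_z(z'))_{z',z\in X}$ is within $\frac12$ of the identity in the $\ell^\infty$ operator norm when $n$ is large. So there are real coefficients $|c_z|\le2$ such that $\phi=\sum_zc_z\psi_z$ takes the prescribed values exactly. Finally,
$$\ln\|\phi\|_*\le\ln(2pn)+\rho dRM+C_2q\ln n\le CnR^{1-d}\ln n .$$
As $d\ge2$, the right side is at most $Cn^{1-1/(d+\tau)}\ln n=o(n^\sigma)$. \qed

\begin{thebibliography}{99}

\bibitem{avila} A. Avila, Global theory of one-frequency Schr\"odinger operators, Acta Math. 215 (2015), 1--54.

\bibitem{aj} A. Avila and S. Jitomirskaya, H\"older continuity of absolutely continuous spectral measures for one-frequency Schr\"odinger operators, Comm. Math. Phys. 301 (2011), 563--581.

\bibitem{bourgain} J. Bourgain, H\"older regularity of integrated density of states for the almost Mathieu operator in a perturbative regime, Lett. Math. Phys. 51 (2000), 83--118.

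\bibitem{bg} J. Bourgain and M. Goldstein, On nonperturbative localization with quasi-periodic potential, Ann. of Math. 152 (2000), 835--879.

\bibitem{csz} H. Cao, Y. Shi and Z. Zhang, Anderson localization and H\"older continuity of the integrated density of states for analytic quasiperiodic Schr\"odinger operators, arXiv:2603.07180.

\bibitem{chan} J. Chan, Method of variations of potential of quasi-periodic Schr\"odinger equations, Geom. Funct. Anal. 17 (2008), 1416--1478.

\bibitem{chul} V. Chulaevsky, Anderson localization for generic deterministic operators, J. Funct. Anal. 262 (2012), 1230--1250.

\bibitem{chs} V. Chulaevsky and Ya. Sinai, Anderson localization for the 1-D discrete Schr\"odinger operator with two-frequency potential, Comm. Math. Phys. 125 (1989), 91--112.

\bibitem{cs} W. Craig and B. Simon, Log H\"older continuity of the integrated density of states for stochastic Jacobi matrices, Comm. Math. Phys. 90 (1983), 207--218.

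\bibitem{df} D. Damanik and J. Fillman, One-Dimensional Ergodic Schr\"odinger Operators I: General Theory, Amer. Math. Soc., 2022.

\bibitem{falconer} K. Falconer, Hausdorff dimension and the exceptional set of projections, Mathematika 29 (1982), 109--115.

\bibitem{gs1} M. Goldstein and W. Schlag, H\"older continuity of the integrated density of states for quasi-periodic Schr\"odinger equations and averages of shifts of subharmonic functions, Ann. of Math. 154 (2001), 155--203.

\bibitem{gs2} M. Goldstein and W. Schlag, Fine properties of the integrated density of states and a quantitative separation property of the Dirichlet eigenvalues, Geom. Funct. Anal. 18 (2008), 755--869.

\bibitem{gsv} M. Goldstein, W. Schlag and M. Voda, On the spectrum of multi-frequency quasiperiodic Schr\"odinger operators with large coupling, Invent. Math. 217 (2019), 603--701.

\bibitem{amor} S. Hadj Amor, H\"older continuity of the rotation number for quasi-periodic co-cycles in $SL(2,\R)$, Comm. Math. Phys. 287 (2009), 565--588.

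\bibitem{hsy} B. Hunt, T. Sauer and J. Yorke, Prevalence: a translation-invariant ``almost every'' on infinite-dimensional spaces, Bull. Amer. Math. Soc. 27 (1992), 217--238.

\bibitem{klein} S. Klein, Localization for quasiperiodic Schr\"odinger operators with multivariable Gevrey potential functions, J. Spectr. Theory 4 (2014), 431--484.

\bibitem{kruger} H. Kr\"uger, Multiscale analysis for ergodic Schr\"odinger operators and positivity of Lyapunov exponents, J. Anal. Math. 115 (2011), 343--387.

\bibitem{ps} Y. Peres and W. Schlag, Smoothness of projections, Bernoulli convolutions, and the dimension of exceptions, Duke Math. J. 102 (2000), 193--251.

\bibitem{puig} J. Puig, A nonperturbative Eliasson's reducibility theorem, Nonlinearity 19 (2006), 355--376.

\bibitem{wz} Z. Wang and Q. Zhou, Square-root profiles and sharp Fourier decay of quasiperiodic spectral measures, arXiv:2610.18259.

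\bibitem{xz} J. Xu and S. Zhang, Energy discontinuity of the Lyapunov exponent for quasiperiodic Schr\"odinger operators with Gevrey potentials, arXiv:2610.32623.

\bibitem{yy} J. Ye and J. You, Sharpness of the acceleration-dependent H\"older exponent for the integrated density of states, arXiv:2611.15014.

\bibitem{zhao} X. Zhao, H\"older continuity of absolutely continuous spectral measure for multi-frequency Schr\"odinger operators, arXiv preprint, January 2020.

\end{thebibliography}

\end{document}
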